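# Period symbols, the Carlitz exponential, and the generalized period conjecture over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brownawell, Chang, Papanikolas and Wei determined the algebraic relations among the period symbols of one CM function field. We determine the relations among the symbols of all CM fields together, and we prove a sharp inequality of Schanuel type for these symbols jointly with arbitrary values of the Carlitz exponential. In particular, their theorem remains true over the field generated by iterated exponentials, and Schanuel's conjecture holds for the Carlitz module. The main tool is a function field analogue of André's generalized period conjecture, which we prove by means of a new zero estimate.

## 1. Introduction

### 1.1. Setting

Let $q$ be a power of a prime $p$. Put $k=\mathbb F_q(\theta)$, $k_\infty=\mathbb F_q((1/\theta))$ and $F=\mathbb F_q(t)$. Let $C$ be the completion of an algebraic closure of $k_\infty$, and let $\bar k$ be the algebraic closure of $k$ in $C$. We write
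$$\exp z=\sum_{i\ge0}z^{q^i}/D_i$$
for the Carlitz exponential. It satisfies $\exp(\theta z)=\theta\exp z+(\exp z)^q$, and its kernel is $\mathbb F_q[\theta]\tilde\pi$.

A *CM field* is a finite separable extension $K/F$ with a subfield $K^+$ such that $\infty$ splits completely in $K^+$ and each place of $K^+$ above $\infty$ has one extension to $K$. Let $J_K$ be the set of $\mathbb F_q$-embeddings $K\to C$ sending $t$ to $\theta$. A *generalized CM type* is a nonzero effective element $\Xi=\sum m_\xi\xi$ of $\mathbb Z[J_K]$ whose coefficients have the same sum on every fibre of $J_K\to J_{K^+}$.

In [BCPW], period symbols $p_K(\xi,\Xi)\in C^\times/\bar k^\times$ are defined for $\xi\in J_K$ and $\Xi\in\mathbb Z[J_K]$. We recall the definition in §5.1, and we use the same notation for representatives in $C^\times$.

### 1.2. Previous results

The main theorem of [BCPW] is the analogue of Shimura's conjecture: for every $\xi_0\in J_K$,
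$$\operatorname{trdeg}_{\bar k}\bar k\big(p_K(\xi,\xi_0):\xi\in J_K\big)=1+[K:F]-[K^+:F].\tag{1}$$

Wei [We] organized the symbols of a class of CM fields, including the cyclotomic ones, into a period distribution. He used (1) to find all relations among special gamma values. Chen and Gezmiş [CG] treated several CM Drinfeld modules whose CM fields are Galois and intersect pairwise in $F$. Maurischat and Namoijam [MN] treated several Drinfeld modules, and hyperderivatives of their periods, under hypotheses on Galois representations.

These results rest on Papanikolas's theorem [Pa], which comes from the criterion of [ABP] and requires the $t$-motive to be defined over $\bar k$. They say nothing about numbers such as $\exp(1)$, or $\exp(\alpha\tilde\pi)$ with $\alpha\in\bar k\setminus k$.

Such numbers are the subject of the Carlitz analogue of Schanuel's conjecture; see [Pe]. Thiery [Th] proved it for algebraic arguments and Papanikolas [Pa] for algebraic values. Denis [De1] proved cases of small transcendence degree, including the independence of $\tilde\pi$ and $\exp(1)$ for $q\ge3$. To my knowledge, the general case has remained open.

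### 1.3. New results

Let $\mathcal G=\operatorname{Gal}(k^{\rm sep}/k)$. Define the *type* of $p_K(\xi,\xi')$ to be the function $\mathcal G\to\mathbb Q$ given by
$$\varphi_{\xi,\xi'}(g)=\frac1{[K:F]}+\mathbf 1_{g\xi=\xi'}-\frac{\mathbf 1_{g\xi|_{K^+}=\xi'|_{K^+}}}{[K:K^+]}.\tag{2}$$
Extend this additively to define the type $\varphi_{\xi,\Xi}$ of $p_K(\xi,\Xi)$. For a generalized CM type one gets $\varphi_{\xi,\Xi}(g)=m_{g\xi}$. The number $\tilde\pi$ is a period symbol of $F$, and its type is the constant function $1$.

**Theorem A.** *Let $\varpi_1,\dots,\varpi_a$ be period symbols of arbitrary CM fields, with types $\varphi_1,\dots,\varphi_a$. Let $\rho$ be the dimension of the $\mathbb Q$-span of these types.*

1. *For integers $n_i$, we have $\prod\varpi_i^{n_i}\in\bar k$ if and only if $\sum n_i\varphi_i=0$. Moreover, $\operatorname{trdeg}_k k(\varpi_1,\dots,\varpi_a)=\rho$.*
2. *Let $y_1,\dots,y_n$ be any elements of $C$ such that $\tilde\pi,y_1,\dots,y_n$ are linearly independent over $k$. Then*
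$$\operatorname{trdeg}_k k(\varpi_1,\dots,\varpi_a,\ y_1,\dots,y_n,\ \exp y_1,\dots,\exp y_n)\ \ge\ \rho+n.$$

Formula (1) is a special case of part 1. No non-degeneracy or disjointness is assumed, and the compositum of the CM fields need not be CM. Part 2 is the main advance. It is sharp, since equality holds whenever the $y_j$ are algebraic over $k(\varpi_1,\dots,\varpi_a)$.

Let $\mathcal E$ be the smallest algebraically closed subfield of $C$ that contains $k$ and is closed under $\exp$. Let $\mathcal L$ be the smallest such field that is also closed under taking preimages by $\exp$.

**Corollary 1.** *Formula (1) remains true with $\bar k$ replaced by $\mathcal E$. Over $\mathcal L$, which contains $\tilde\pi$, the transcendence degree drops by exactly one.*

**Corollary 2.** *Let $\mathcal P$ be the algebraic closure of the field generated over $k$ by all period symbols. Suppose $\tilde\pi,y_1,\dots,y_n$ are linearly independent over $k$. If all $y_j$ lie in $\mathcal P$, then the $\exp y_j$ are algebraically independent over $\mathcal P$. If all $\exp y_j$ lie in $\mathcal P$, then the $y_j$ are algebraically independent over $\mathcal P$.*

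For example, let $K$ be a quadratic CM field with $K^+=F$, and let $\alpha\in\bar k\setminus k$. Then
$$\tilde\pi,\qquad p_K(\xi,\xi),\qquad \exp(\alpha\tilde\pi),\qquad \exp(1)$$
are algebraically independent. The first three correspond to $\pi$, $\Gamma(1/4)$ and $e^\pi$ in Nesterenko's theorem [Ne].

**Corollary 3 (Schanuel's conjecture for the Carlitz module).** *If $y_1,\dots,y_n\in C$ are linearly independent over $k$, then*
$$\operatorname{trdeg}_k k(y_1,\dots,y_n,\exp y_1,\dots,\exp y_n)\ge n.$$

Theorem A follows from a general result. Let $\mathbb T\subset C[[t]]$ be the Tate algebra, and let $\mathbb E\subset\mathbb T$ be the ring of entire series. Write $f^{(j)}$ for the result of raising all coefficients of $f$ to the power $q^j$.

**Theorem B.** *Let $L$ be any field with $k\subset L\subset C$. Let $\Phi\in\operatorname{Mat}_r(L[t])$ satisfy $\det\Phi^{(i)}(\theta)\ne0$ for all $i\ge1$. Let $\Psi\in\operatorname{GL}_r(\mathbb T)$ satisfy $\Psi^{(-1)}=\Phi\Psi$. Then $\Psi$ is entire, and*
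$$\operatorname{trdeg}_k L(\Psi(\theta))\ \ge\ \operatorname{trdeg}_{C(t)}C(t)(\Psi).$$

The hypothesis holds when $\det\Phi$ is a nonzero constant times a power of $t-\theta$. Hence it holds for every uniformizable dual $t$-motive over $C$. The right side is the dimension of the Galois group of the difference equation. Thus Theorem B is the analogue of André's generalized period conjecture [An]. For motives over $\bar k$ it is Papanikolas's theorem.

### 1.4. Method

We show that a nonzero polynomial of degree $D$ in $t$, $\Psi$ and the coefficients of $\Phi$ has at most $D^{1+o(1)}$ zeros in a fixed disc. This needs no Diophantine hypothesis on those coefficients. Evaluation at $\theta^{1/Q}$ is then injective on such functions for $Q$ slightly larger than $D$, and a dimension count gives Theorem B.

Treating Frobenius difference equations as Mahler equations is an idea of Denis [De2]. Amou [Am] used a zero estimate to study classical Mahler functions at a transcendental point. The count at the end of §3 is modelled on Abhyankar's inequality for valuations. Section 5 uses divisors of trivializations as in [ABP], the logarithm motives of [Pa], and the standard Kolchin–Ostrowski argument.

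## 2. Normalization

Let $v$ be the valuation of $C$ with $v(\theta)=-1$, so that $v(C^\times)=\mathbb Q$. For a polynomial, an element of $\mathbb T$, or a matrix of these, $v$ denotes the least valuation of a coefficient.

**Lemma 2.1.** *If $\Psi\in\operatorname{GL}_r(\mathbb T)$, there is $U\in\operatorname{GL}_r(\bar k[t])$ with $v(U\Psi-I)>0$.*

*Proof.* Write $\Psi=S\operatorname{diag}(u,1,\dots,1)$ with $S\in\operatorname{SL}_r(\mathbb T)$ and $u\in\mathbb T^\times$. The ring $\mathbb T$ is Euclidean by Weierstrass division, so $S$ is a product of elementary matrices. Since $\bar k[t]$ is dense in $\mathbb T$, there is $U_0\in\operatorname{SL}_r(\bar k[t])$ with $U_0S$ arbitrarily close to $I$. There is also $c\in\bar k^\times$ with $v(u/c-1)>0$. Take $U=\operatorname{diag}(c^{-1},1,\dots,1)U_0$. ∎

In Theorem B, replace $\Psi$ by $U\Psi$ and put $A=U\Phi^{(1)}(U^{(1)})^{-1}$. Then $A$ is a polynomial matrix with coefficients algebraic over $L$, and
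$$\Psi=A\Psi^{(1)},\quad v(\Psi-I)>0,\quad v(A-I)>0,\quad \det A^{(i)}(\theta)\neq0\ \ (i\ge0).\tag{3}$$

Fix $e\ge1$ with $\deg_tA\le e$. Let $x=(x_i)$ be the finite tuple consisting of $1/\theta$ and all coefficients of the entries of $A-I$. Put
$$\mu=\min_i v(x_i)>0,\qquad A_j=AA^{(1)}\cdots A^{(j-1)}.$$
Then $\Psi=\lim A_j$, so $v(\Psi-I)\ge\mu$, and
$$\Psi=A_j\Psi^{(j)},\qquad \deg_tA_j\le ej,\qquad v(\Psi-A_j)\ge q^j\mu.\tag{4}$$
In particular, $\Psi$ is entire. Define
$$d=\operatorname{trdeg}_kk(x),\qquad s=\operatorname{trdeg}_{k(x)}k(x,\Psi(\theta)),\qquad m=\operatorname{trdeg}_{k(x,t)}k(x,t,\Psi).$$
The left side in Theorem B is at least $d+s$, and the right side is at most $m$. So it suffices to prove
$$m\le d+s.\tag{5}$$

## 3. The zero estimate

For $0\ne E=\sum E_\ell t^\ell\in\mathbb E$, put
$$w(E)=\min_\ell\big(v(E_\ell)-\sqrt2\,\ell\big),$$
and put $w(0)=\infty$. This is a valuation on $\mathbb E$. Since $\sqrt2$ is irrational, the minimum is attained at a unique index $z(E)$. Moreover, $w(E)\in\mathbb Q-\sqrt2\,z(E)$, so $w(E)$ determines $z(E)$.

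By the theory of Newton polygons, $z(E)$ is the number of zeros of $E$ of valuation greater than $-\sqrt2$, counted with multiplicity. For $j\ge0$,
$$w(E^{(-j)})\le q^{-j}w(E),\qquad z(E^{(-j)})\ge z(E).\tag{6}$$
The first inequality is immediate from the definition. The second holds because the zeros of $E^{(-j)}$ are the $q^j$-th roots of the zeros of $E$, with the same multiplicities.

Let $S_D\subset\mathbb E$ be the $\mathbb F_q$-span of the monomials of degree at most $D$ in the $x_i$, in $t$, and in the entries of $\Psi$. Let $\nu$ be the number of these generators. Then $\dim S_D\le(D+1)^\nu$.

**Proposition 3.1.** *Let $0<\eta<1$. For all large $D$, every nonzero $E\in S_D$ satisfies $z(E)<D^{1+\eta}$.*

A function with too many zeros must involve very large cancellation. From it we construct another function with too many zeros but far less cancellation. Repeating this produces more scales of cancellation than a ring with $\nu$ generators allows.

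### 3.1. Cancellation and size

Let $X$ be an $r\times r$ matrix of indeterminates. For $P\in C[t,X]$, write $\hat P=P(t,\Psi)$, and let $\deg P$ be the total degree. For $P\neq0$, define the *cancellation*
$$\lambda(P)=w(\hat P)-v(P)\in\mathbb R\cup\{\infty\}.$$

For $H\ge1$, let $q^j$ be the largest power of $q$ not exceeding $H$. Let $R_H\subset C$ be the $\mathbb F_q$-span of the products $\prod x_i^{\alpha_i}$ with $\alpha_i\in q^{-j}\mathbb Z_{\ge0}$ and $\sum\alpha_i\le H$. These spaces increase with $H$, and
$$R_HR_{H'}\subset R_{H+H'},\qquad R_H^{1/q^i}\subset R_{q^iH}.\tag{7}$$
We say that $P$ has *size at most $H$* if some nonzero scalar multiple of $P$ has all its coefficients in $R_H$. Size, $\lambda(P)$ and $z(\hat P)$ are all unchanged by scaling $P$.

Fix $\eta$. For $1\le\beta<1+\eta$, a *$\beta$-family* is a family of polynomials $P_D$, indexed by an infinite set of positive integers $D$, such that
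$$\deg P_D\le D^\beta,\qquad P_D\text{ has size }D^{O(1)},\qquad \hat P_D\ne0,\qquad z(\hat P_D)\ge D^{1+\eta}.$$
Implied constants never depend on $D$, and we freely discard finitely many indices. We write $a_D\ggg b_D$ if both are positive and $\log(a_D/b_D)/\log D\to\infty$.

**Lemma 3.2.** *Every $\beta$-family satisfies $\lambda(P_D)\ggg1$.*

*Proof.* Scale $P=P_D$ so that $v(P)=0$, and put $\ell=z(\hat P)$. Let $j$ be the largest integer with $ejD^\beta<\ell$. Then $e(j+1)\ge D^{1+\eta-\beta}$, so $j\ge1$ for large $D$.

By (4), the polynomial $P(t,A_j)$ has degree less than $\ell$, and $v(\hat P-P(t,A_j))\ge q^j\mu$. So the coefficient of $t^\ell$ in $\hat P$ has valuation at least $q^j\mu$. Hence
$$\lambda(P)\ge q^j\mu-\sqrt2\,e(j+1)D^\beta.$$
Since $D$ is bounded by a fixed power of $e(j+1)$, the right side is eventually at least $q^j\mu/2$, and $q^j\ggg1$. ∎

### 3.2. Descent

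**Lemma 3.3.** *Let $(P_D)$ be a $\beta$-family, and let $\varepsilon>0$ satisfy $\beta+2\varepsilon<1+\eta$. After shrinking the index set, there is a $(\beta+2\varepsilon)$-family $(P'_D)$ with $\lambda(P_D)\ggg\lambda(P'_D)$.*

*Proof.* Write $P=P_D$ and $\lambda=\lambda(P)$. This is finite, and it is positive by Lemma 3.2. Put
$$\kappa=\lceil D^\varepsilon\rceil,\qquad \Delta_l=2^l\lceil D^{\beta+3\varepsilon/2}\rceil\quad(l\ge0).$$

*Step 1: approximate relations.* Let $a\ge1$ and $l\ge0$ be integers. Call $G\in C[t,X]$ an *$(a,l)$-relation* if
$$v(G)=0,\qquad \deg G\le\Delta_l,\qquad G\text{ has size at most }D^a,\qquad w(\hat G)\ge\lambda D^{-a}.$$
The reductions of these polynomials modulo the maximal ideal span a subspace of $\bar{\mathbb F}_q[t,X]_{\le\Delta_l}$. Choose a set $\mathcal N(a,l)$ of $(a,l)$-relations whose reductions form a basis of this subspace. Choose a set $\mathcal M(a,l)$ of monomials forming a basis of a complement, and put $h_D(a,l)=|\mathcal M(a,l)|$.

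The union of the two sets is a basis of $C[t,X]_{\le\Delta_l}$. The valuation of a linear combination of this basis is the least valuation of its coefficients. We have the following two properties.

**(a)** Every $G$ in the $C$-span of $\mathcal N(a,l)$ satisfies $w(\hat G)\ge v(G)+\lambda D^{-a}$.

**(b)** Every nonzero $G$ of size at most $D^a$ in the $C$-span of $\mathcal M(a,l)$ satisfies $\lambda(G)<\lambda D^{-a}$.

Property (a) follows from the ultrametric inequality. If (b) failed, a scalar multiple of $G$ would be an $(a,l)$-relation, and its nonzero reduction would lie in both the subspace and its complement.

By (a), the polynomial $1$ is not in the span of $\mathcal N(a,l)$. Hence
$$1\le h_D(a,l)\le(\Delta_l+1)^\nu.$$

*Step 2: choice of parameters.* By a diagonal argument, shrink the index set so that, for every fixed $(a,l)$, the ratio $\log h_D(a,l)/\log D$ converges to a limit $\gamma(a,l)\in[0,2\nu]$. Put $\gamma(l)=\inf_a\gamma(a,l)$.

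The sequence $\gamma(l)$ is bounded, so some $l$ satisfies $\gamma(l+1)<\gamma(l)+\varepsilon$. Then some $a$ satisfies $\gamma(a,l+1)<\gamma(l)+\varepsilon$. Fix these $a$ and $l$. For every fixed $b$, the inequality
$$h_D(a,l+1)<\kappa\,h_D(b,l)\tag{8}$$
holds for large $D$. We can therefore choose integers $b=b_D\to\infty$ for which (8) holds.

*Step 3: a Frobenius root.* Let $j$ be minimal with $q^j\ge2\kappa D^a$, so that $j=O(\log D)$. Put
$$T(t,X)=P^{(-j)}\big(t,A_j^{(-j)}X\big).$$
By (4), $\hat T=\hat P^{(-j)}$. By (7), $T$ has size $D^{O(1)}$. Also $\deg T\le(1+ej)D^\beta$, and $v(T)\ge q^{-j}v(P)$ because $v(A_j)\ge0$. Together with (6), this gives, for large $D$,
$$\kappa\deg T\le\Delta_l,\qquad \lambda(T)\le\frac{\lambda D^{-a}}{2\kappa},\qquad z(\hat T)\ge D^{1+\eta}.\tag{9}$$
Rescale $T$ so that its coefficients lie in $R_{D^{O(1)}}$. This does not affect (9).

*Step 4: an approximate equation for $T$.* Consider the $\kappa h_D(b,l)$ products $MT^i$ with $M\in\mathcal M(b,l)$ and $0\le i<\kappa$. They have degree at most $\Delta_{l+1}$. By (8), they are linearly dependent modulo the span of $\mathcal N(a,l+1)$. So there are $G_i$ in the span of $\mathcal M(b,l)$, not all zero, with
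$$W:=\sum_{0\le i<\kappa}G_iT^i\in\operatorname{span}_C\mathcal N(a,l+1).$$

After rescaling the elements of $\mathcal N(a,l+1)$, this dependence is a homogeneous linear system with $D^{O(1)}$ equations and with entries in $R_{D^{O(1)}}$. These bounds do not depend on $b$, because $\mathcal M(b,l)$ consists of monomials. By Cramer's rule, the system has a nonzero solution whose coordinates are zero or signed minors. In this solution some $G_i$ is nonzero, because $\mathcal N(a,l+1)$ is linearly independent.

By (7), we may thus assume that the $G_i$ have size $D^{O(1)}$. Since $b\to\infty$, their size is at most $D^b$ for large $D$. Property (b) now gives
$$\lambda(G_i)<\lambda D^{-b}\quad\text{whenever }G_i\ne0.\tag{10}$$

*Step 5: transfer of zeros.* Let $u=\min_iv(G_iT^i)$, attained at $i_0$. By (a),
$$w(\hat W)\ge u+\lambda D^{-a}.$$
On the other hand, (9) and (10) give, for large $D$,
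$$w(\hat G_{i_0}\hat T^{i_0})=u+\lambda(G_{i_0})+i_0\lambda(T)<u+\lambda D^{-a}.$$
So two nonzero terms of the sum $\hat W=\sum\hat G_i\hat T^i$ have the same $w$-value. Let their indices be $i<i'$. The two terms then have the same number $z$ of zeros, and therefore
$$z(\hat G_i)=z(\hat G_{i'})+(i'-i)z(\hat T)\ge D^{1+\eta}.$$

Take $P'_D=G_i$. Its degree is at most $\Delta_l$, which is at most $D^{\beta+2\varepsilon}$ for large $D$. So $(P'_D)$ is a $(\beta+2\varepsilon)$-family. Lemma 3.2 and (10) give $0<\lambda(P'_D)<\lambda D^{-b}$, and $b\to\infty$. ∎

### 3.3. Proof of Proposition 3.1

If the proposition fails, there is a $1$-family. Apply Lemma 3.3 $\nu$ times with $\varepsilon=\eta/(4\nu)$. For infinitely many $D$, we obtain polynomials $P_0,\dots,P_\nu$ of degree at most $D^2$ and size at most $H_0=D^{O(1)}$ whose cancellations satisfy
$$\lambda_0\ggg\lambda_1\ggg\dots\ggg\lambda_\nu>0.$$

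Scale each $P_i$ to have coefficients in $R_{H_0}$, and let $c_i$ be a coefficient of least valuation. Let $Q$ be the largest power of $q$ not exceeding $H_0$. The ordinary powers $f_i=\hat P_i^{\,Q}$ and $g_i=c_i^Q$ lie in $S_H$ for an integer $H=D^{O(1)}$, and $w(f_i)-w(g_i)=Q\lambda_i$.

Put $B=((\nu+2)H)^\nu+1$. Since $B=D^{O(1)}$, we have $\lambda_i\ge B\lambda_{i+1}$ for large $D$. The $B^{\nu+1}$ products
$$\prod_{i=0}^\nu f_i^{n_i}g_i^{B-n_i}\qquad(0\le n_i<B)$$
then have distinct $w$-values, so they are linearly independent over $\mathbb F_q$. But they lie in $S_{(\nu+1)BH}$, whose dimension is at most $((\nu+2)BH)^\nu<B^{\nu+1}$. This is a contradiction. ∎

## 4. Proof of Theorem B

**Lemma 4.1.** *It suffices to prove (5) when the $x_i$ lie in a finite extension of $k_\infty$.*

*Proof.* Replace the coefficients $x_i$ of $A-I$ by indeterminates $Z_i$, obtaining a matrix $A(Z)$. Write
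$$A(Z)A(Z^q)A(Z^{q^2})\cdots=\sum_\ell\Psi_\ell(Z)t^\ell.$$
The entries of $\Psi_\ell(Z)$ lie in $\mathbb F_q[[Z]]$, and they have order at least $q^j$ when $\ell>ej$.

Choose $c$ algebraic over $k_\infty$ with $0<v(c)\le\mu$. Put $K_0=k_\infty(c)$, and let $\mathcal T=K_0\langle Z/c\rangle$ be the Tate algebra in the variables $Z_i/c$. It contains the entries of all $\Psi_\ell(Z)$ and of $\sum_\ell\Psi_\ell(Z)\theta^\ell$.

The image $\mathcal A\subset C$ of $\mathcal T$ under evaluation at $x$ is an affinoid $K_0$-algebra and a domain. Let $\mathcal A_0\subset\mathcal A$ be the countable $k$-algebra generated by $x$ and by the entries of all $\Psi_\ell(x)$ and of $\Psi(\theta)$.

We use two standard facts [BGR, §§6.1.2–6.1.3]. A nonzero affinoid algebra is finite over a subalgebra isomorphic to a Tate algebra $T_n$. Every homomorphism of affinoid $K_0$-algebras is continuous.

Choose such a $T_n\subset\mathcal A$. Each nonzero $f\in\mathcal A_0$ divides a nonzero $f'\in T_n$, namely the constant term of an integral equation of least degree. The zero set of $f'$ in $\mathcal O_{K_0}^n$ is closed and nowhere dense. By Baire's theorem, there is a point at which no $f'$ vanishes. A maximal ideal of $\mathcal A$ above this point gives a $K_0$-homomorphism $\mathcal A\to K_1\subset C$, with $K_1/K_0$ finite, which is injective on $\mathcal A_0$.

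By continuity, the composite $\mathcal T\to K_1$ is evaluation at a point $x'$ with $v(x_i')\ge v(c)$. Injectivity on $\mathcal A_0$ shows that $A(x')$ and $\sum\Psi_\ell(x')t^\ell$ satisfy (3). It also shows that they have the same invariants $d,s,m$, because these invariants are determined by the polynomial relations over $k$ among the generators of $\mathcal A_0$. ∎

Assume now that $x$ has coordinates in a finite extension $K_1$ of $k_\infty$, with $v(K_1^\times)=e_1^{-1}\mathbb Z$. Then $S_D\subset K_1[[t]]$. Fix $0<\eta<1$, let $D$ be large, and let $Q=q^j$ be minimal with $Q\ge e_1D^{1+\eta}$. Consider the $\mathbb F_q$-linear map
$$S_D\longrightarrow C,\qquad E\longmapsto E^{(j)}(\theta)=E(\theta^{1/Q})^Q.\tag{11}$$

*The map is injective.* Suppose a nonzero $E\in S_D$ vanishes at $\theta^{1/Q}$. Then its Newton polygon has a side of slope $1/Q$. The height of this side is a positive multiple of $1/e_1$, so its horizontal length is at least $Q/e_1$. Hence $z(E)\ge D^{1+\eta}$, contradicting Proposition 3.1.

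*The source is large.* Among the generators used to define $S_D$, there are $d+2+m$ that are algebraically independent over $\mathbb F_q$. Hence $\dim S_D\gg D^{d+2+m}$.

*The image is small.* Let $V_H$ be the $\mathbb F_q$-span of the monomials of degree at most $H$ in $x$ and $\theta$. The ring $\mathbb F_q[x,\theta]$ has dimension $d+1$, so $\dim V_H=O(H^{d+1})$.

The entries of $A_j(\theta)$ lie in $V_{O(Q)}$, and $\delta=\det A_j(\theta)$ is nonzero by (3). By (4), $\Psi^{(j)}(\theta)=A_j(\theta)^{-1}\Psi(\theta)$. Thus, for $E\in S_D$, the number $\delta^DE^{(j)}(\theta)$ is a polynomial of degree at most $D$ in the entries of $\Psi(\theta)$, with coefficients in $V_{O(QD)}$.

Choose, independently of $D$, a transcendence basis $\tau=(\tau_1,\dots,\tau_s)$ of $k(x,\Psi(\theta))$ over $k(x)$. Choose a linear basis $b_1=1,b_2,\dots,b_h$ of the same field over $k(x,\tau)$. Let $0\ne\delta_0\in\mathbb F_q[x,\tau]$ be a common denominator of the matrices of multiplication by the entries of $\Psi(\theta)$ in this basis. Then
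$$(\delta_0\delta)^DE^{(j)}(\theta)\in\sum_{i=1}^h\ \sum_{|\alpha|\le O(D)}V_{O(QD)}\,\tau^\alpha b_i.$$
So the image of (11) has dimension $O((QD)^{d+1}D^s)$.

Since $Q=O(D^{1+\eta})$, comparing dimensions as $D\to\infty$ gives
$$d+2+m\le(2+\eta)(d+1)+s.$$
Letting $\eta\to0$ proves (5), and with it Theorem B. ∎

## 5. The functions behind Theorem A

### 5.1. What we use from [BCPW]

Let $O_K$ be the integral closure of $\mathbb F_q[t]$ in $K$. For $\xi\in J_K$, let $\mathfrak P_\xi$ be the corresponding maximal ideal of $O_K\otimes_{\mathbb F_q}\bar k$. For each generalized CM type $\Xi=\sum m_\xi\xi$, there is a dual $t$-motive $M$ over $\bar k$ with the following properties [BCPW, §§4.2, 4.3, 5.2, 6.2 and Appendix B].

* The module $M$ is projective of rank one over $O_K\otimes\bar k$. Its operator $\sigma$ is semilinear for $f\mapsto f^{(-1)}$, commutes with $O_K$, and satisfies $\sigma M=\prod\mathfrak P_\xi^{m_\xi}M$.
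* For a $\bar k[t]$-basis $\mathbf m$, write $\sigma\mathbf m=\Phi_M\mathbf m$. Then $\det\Phi_M$ is a nonzero constant times a power of $t-\theta$, and there is $\Psi_M\in\operatorname{GL}_{[K:F]}(\mathbb T)$ with $\Psi_M^{(-1)}=\Phi_M\Psi_M$. The entries of $\Psi_M^{-1}\mathbf m$ form an $\mathbb F_q[t]$-basis of the Betti module $H_M=(\mathbb T\otimes M)^\sigma$.
* Take a nonzero linear form on $M/\mathfrak P_\xi M$ and extend it using evaluation at $t=\theta$. Its value on any nonzero element of $H_M$ represents $p_K(\xi,\Xi)$. Moreover, $\bar k(\Psi_M(\theta))=\bar k(p_K(\xi,\Xi):\xi\in J_K)$.

The symbols extend multiplicatively to the group generated by the generalized CM types. The remaining symbols are defined multiplicatively from
$$p_K(\xi,\xi')=\tilde\pi^{1/[K:F]}\;p_K\Big(\xi,\ [K:K^+]\xi'-\sum_{\xi''|_{K^+}=\xi'|_{K^+}}\xi''\Big)^{1/[K:K^+]};\tag{12}$$
see [BCPW, §5.3]. We also use that the Taylor coefficients of $\Psi_M$ lie in $\bar k$ [ABP, Proposition 3.1.3].

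### 5.2. Generating functions

Let $\mathbb M$ be the fraction field of $\mathbb E$. The automorphism $\sigma:f\mapsto f^{(-1)}$ of $\mathbb M$ has fixed field $F$ [Pa, Lemma 3.3.2].

Put $y_0=\tilde\pi$, and let $y_1,\dots,y_n$ be as in Theorem A. The Anderson generating functions
$$f_j=\sum_{\ell\ge0}\exp\Big(\frac{y_j}{\theta^{\ell+1}}\Big)t^\ell=\sum_{\ell\ge0}\frac{y_j^{q^\ell}}{D_\ell(\theta^{q^\ell}-t)}\in\mathbb T\cap\mathbb M\tag{13}$$
satisfy $f_j^{(1)}=(t-\theta)f_j+\exp y_j$. Hence $f_j^{(1)}(\theta)=\exp y_j-y_j$.

The function $\Omega=1/f_0^{(1)}$ is a nonzero constant times $\prod_{\ell\ge1}(1-t/\theta^{q^\ell})$ [AT, §2.5]. For $j\ge1$, put $u_j=\Omega f_j^{(1)}$. Then
$$\sigma\Omega=(t-\theta)\Omega,\qquad \sigma u_j=u_j-(\exp y_j)\Omega,\tag{14}$$
$$\Omega(\theta)=-1/\tilde\pi,\qquad u_j(\theta)=(y_j-\exp y_j)/\tilde\pi.\tag{15}$$

### 5.3. Period symbols as values of functions on a curve

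For a finite separable extension $N/F$, put
$$\mathbb M_N=N\otimes_F\mathbb M,\qquad B_N=N\otimes_FC(t).$$
Both are finite products of fields, and the $\sigma$-invariants of each are $N$. Their elements are respectively meromorphic and rational functions on the smooth affine curve $\operatorname{Spec}(O_N\otimes_{\mathbb F_q}C)$, which may be disconnected.

The points of this curve are the $\mathbb F_q$-homomorphisms $\zeta:O_N\to C$. Define $\zeta^{(\ell)}(\alpha)=\zeta(\alpha)^{q^\ell}$. Points above $t=\theta^{q^\ell}$ are unramified over the $t$-line.

**Lemma 5.1.** *For $M$ as in §5.1, there is a unit $\omega$ of $K\otimes_F\bar k(t)(\Psi_M)$ with the following properties.*

1. *We have $\sigma\omega/\omega\in B_K^\times$.*
2. *At each $\xi\in J_K$, the function $\omega$ is regular and nonzero, and $\omega(\xi)$ represents $p_K(\xi,\Xi)$.*
3. *Outside a finite set, the divisor of $\omega$ is $-\sum_{\ell\ge1}\sum_\xi m_\xi\,\xi^{(\ell)}$.*

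*Proof.* Choose $m_0\in M$ generating $M/(t-\theta)M$ over $O_K\otimes\bar k$. Every component of the curve meets $J_K$. So $m_0$, viewed as a section of the line bundle $M$, has finitely many zeros, and none of them lies in $J_K$.

Take $0\ne\gamma\in H_M$ and write $\gamma=\omega m_0$. The space $F\otimes H_M$ is one-dimensional over $K$, and it spans $\bar k(t)(\Psi_M)\otimes M$. Hence $\omega$ is a unit. The equation $\sigma\gamma=\gamma$ gives property 1.

The difference equation shows that $\det\Psi_M$ is a constant times a power of $\Omega$. So $\gamma$ has poles only above the points $\theta^{q^\ell}$ with $\ell\ge1$. Choose $0\ne a\in\mathbb F_q[t]$ with $aH_M\subset O_K\gamma$. Since $\Psi_M$ is entire, $aM\subset(O_K\otimes_{\mathbb F_q[t]}\mathbb E)\gamma$. So $\gamma$ vanishes only above the roots of $a$. In particular, $\gamma$ has order zero on $J_K$, and property 2 follows from the definition of the symbols.

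Finally, $\gamma=\sigma\gamma$ and $\sigma M=\prod\mathfrak P_\xi^{m_\xi}M$ give
$$\operatorname{ord}_\zeta\gamma=\operatorname{mult}_\zeta\Xi+\operatorname{ord}_{\zeta^{(1)}}\gamma$$
at every point $\zeta$. Thus $\operatorname{ord}_{\xi^{(\ell)}}\gamma=-m_\xi$ for $\ell\ge1$, which proves property 3. ∎

Now fix finitely many generalized CM types $(K_i,\Xi_i)$, with motives $M_i$ and functions $\omega_i$. Include the Carlitz motive, for which $K=F$ and we take $\omega=1/\Omega$. Let $V$ be the $\mathbb Q$-span of all $\varphi_{\xi,\Xi_i}$ with $\xi\in J_{K_i}$.

Choose a finite Galois extension $N/F$ containing all the $K_i$; it need not be CM. Fix $\zeta_0\in J_N$ and write $B=B_N$. Each $\xi\in J_{K_i}$ equals $\zeta_0\circ\iota$ for a unique $F$-embedding $\iota:K_i\to N$. Put $\omega_{i,\xi}=\iota(\omega_i)\in\mathbb M_N^\times$.

By Lemma 5.1, $\omega_{i,\xi}(\zeta_0)$ represents $p_{K_i}(\xi,\Xi_i)$. Outside a finite set, the divisor of $\omega_{i,\xi}$ is supported on the points $(g\zeta_0)^{(\ell)}$ with $g\in\mathcal G$ and $\ell\ge1$. The order at such a point is $-\varphi_{\xi,\Xi_i}(g)$.

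**Lemma 5.2.** *A Laurent monomial $\omega=\prod\omega_{i,\xi}^{n_{i,\xi}}$ lies in $B$ if and only if $\sum n_{i,\xi}\varphi_{\xi,\Xi_i}=0$. In that case $\omega(\zeta_0)\in\bar k^\times$.*

*Proof.* The sum vanishes exactly when $\omega$ has finitely many zeros and poles. This certainly holds if $\omega\in B$.

Conversely, suppose it holds. Then $\omega$ is analytic and has no zeros on a small punctured disc around each point at infinity. Its Laurent series there has one term that is dominant at all small radii, so it has no terms of lower degree. Thus $\omega$ is meromorphic on the complete curve, and hence rational.

In that case, the coordinates of $\omega$ in an $F$-basis of $N$ lie in $C(t)\cap\bar k((t))=\bar k(t)$. So its value at the $\bar k$-point $\zeta_0$ is algebraic. ∎

### 5.4. Functional independence

**Proposition 5.3.** *Let $\Lambda$ be the field generated over $C(t)$ by $u_1,\dots,u_n$ and the entries of all the $\Psi_{M_i}$. Then $\operatorname{trdeg}_{C(t)}\Lambda\ge\dim V+n$.*

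*Proof.* In this proof, "stable" means stable under $\sigma$ and $\sigma^{-1}$.

*The CM functions.* The invariants of $B$ form a field, so $\sigma$ permutes the factors of $B$ transitively. Hence $B\omega$ is a simple $B[\sigma^{\pm1}]$-module for each Laurent monomial $\omega$.

Suppose an isomorphism $B\omega\to B\omega'$ sends $\omega$ to $b\omega'$. Then $b\omega'/\omega$ is invariant, so it lies in $N^\times$, and $B\omega=B\omega'$. Therefore the ring $\mathcal R=\sum_\omega B\omega$ is the direct sum of the distinct $B\omega$, and every nonzero stable submodule contains one of them.

It follows that $\mathcal R$ has no nonzero proper stable ideal. By Lemma 5.2, it also follows that functions $\omega_{i,\xi}$ whose types form a basis of $V$ are algebraically independent over $C(t)$.

*Reduction to an additive relation.* We claim that $u=(u_1,\dots,u_n)$ satisfies no nonzero polynomial over $\mathcal R$. Suppose that the ideal $I\subset\mathcal R[Y_1,\dots,Y_n]$ of relations is nonzero.

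Extend $\sigma$ to $\mathbb M_N[Y]$ by $\sigma Y_j=Y_j-(\exp y_j)\Omega$. By (14), each $Y_j-u_j$ is invariant, and $I$ is stable. Order monomials by degree and then lexicographically. Let $Y^\alpha$ be the least leading monomial of a nonzero element of $I$. The corresponding leading coefficients, together with $0$, form a nonzero stable ideal of $\mathcal R$. So some $P\in I$ has leading term exactly $Y^\alpha$, and $\alpha\neq0$.

Minimality gives $\sigma P=P$. Hence $P=P_0(Y-u)$ for some nonzero $P_0\in N[Y]$ with $P_0(0)=0$.

Let $\partial$ be a Hasse derivative of positive order. Then $\partial P-(\partial P_0)(0)$ lies in $I$ and involves only monomials smaller than $Y^\alpha$, so it is zero. Thus every such $\partial P_0$ is constant, and $P_0(Y+Y')=P_0(Y)+P_0(Y')$. Consequently
$$P_0=\sum_{i,j}c_{ij}Y_j^{p^i}\quad(c_{ij}\in N),\qquad P_0(u)=-P(0)\in\mathcal R.$$

*Separating the powers of $p$.* Put $U_i=\sum_jc_{ij}u_j^{p^i}$, so that $P_0(u)=\sum_iU_i$. By (14), $(\sigma-1)U_i\in B\Omega^{p^i}$, and these modules are distinct summands of $\mathcal R$. Let $b_i\Omega^{p^i}$ be the component of $P_0(u)$ in $B\Omega^{p^i}$. Comparing components of $(\sigma-1)P_0(u)$ shows that $U_i-b_i\Omega^{p^i}$ is invariant, so it lies in $N$.

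Fix $i$ with some $c_{ij}\ne0$. Apply an $F$-linear form $N\to F$ that does not kill this $c_{ij}$. Then divide by $\Omega^{p^i}$, apply $\sigma$, and clear denominators. We obtain
$$\sum_{j=0}^nc_jf_j^{p^i}\in C(t),\tag{16}$$
with $c_j\in\mathbb F_q[t]$ not all zero.

*Residues.* Write $c_j=\sum_{0\le h<p^i}t^ha_{jh}^{p^i}$ with $a_{jh}\in\mathbb F_q[t]$. The function in (16) is then
$$\sum_ht^h\Big(\sum_ja_{jh}f_j\Big)^{p^i}.$$
Choose $\ell$ such that this rational function is regular at $\theta^{q^\ell}$. By (13), $\sum_ja_{jh}f_j$ has at most a simple pole there, with residue
$$r_h=-D_\ell^{-1}\Big(\sum_ja_{jh}(\theta)y_j\Big)^{q^\ell}.$$
Regularity forces $(t-\theta^{q^\ell})^{p^i}$ to divide $\sum_hr_h^{p^i}t^h$, which has degree less than $p^i$. So every $r_h$ vanishes. This contradicts the linear independence of $y_0,\dots,y_n$ over $k$, and the claim is proved.

*Conclusion.* The ring $N\otimes_F\Lambda$ therefore contains a polynomial ring over $C(t)$ in $\dim V+n$ variables. It is also a finite product of finite extensions of $\Lambda$. The polynomial ring is a domain, so it injects into one of the factors. ∎

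## 6. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** For each CM field that occurs, choose finitely many generalized CM types generating the same group as all of them. Use these types and the Carlitz type as the family in §5.3.

The group $C^\times/\bar k^\times$ is a $\mathbb Q$-vector space. By Lemma 5.2, there is a $\mathbb Q$-linear map
$$\mathscr P:V\to C^\times/\bar k^\times,\qquad \mathscr P(\varphi_{\xi,\Xi_i})=p_{K_i}(\xi,\Xi_i).$$
Comparing (2) with (12) shows that $\varphi_1,\dots,\varphi_a$ lie in $V$ and map to $\varpi_1,\dots,\varpi_a$.

Write $u$ and $\exp y$ for the column vectors with entries $u_j$ and $\exp y_j$, $1\le j\le n$. By (14),
$$\begin{pmatrix}\Omega&0\\u&I_n\end{pmatrix}^{(-1)}=\begin{pmatrix}t-\theta&0\\-\exp y&I_n\end{pmatrix}\begin{pmatrix}\Omega&0\\u&I_n\end{pmatrix}.$$
Apply Theorem B, with $L=\bar k(\exp y)$, to the direct sum of this system and the systems $(\Phi_{M_i},\Psi_{M_i})$. By §5.1, (15) and Proposition 5.3, the inequality
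$$\operatorname{trdeg}_k\bar k\big(\mathscr P(V'),\,y,\,\exp y\big)\ge\dim V'+n\tag{17}$$
holds for $V'=V$.

For any subspace $V'\subset V$, the field $\bar k(\mathscr P(V'))$ is algebraic over the field generated by the images of a basis of $V'$. Extend such a basis to a basis of $V$. Removing the additional generators lowers the transcendence degree by at most $\dim V-\dim V'$. So (17) holds for every subspace $V'$.

Taking $V'$ to be the span of the $\varphi_i$ proves part 2. The case $n=0$ gives transcendence degree exactly $\rho$. Applied to lines $V'$, it also shows that $\mathscr P$ is injective. This proves part 1. ∎

**Recovering (1).** The matrix $(\varphi_{\xi,\xi'}(1))_{\xi,\xi'}$ is an orthogonal projection of $\mathbb Q^{J_K}$. Its image is spanned by the constant vectors and the vectors with sum zero on every fibre over $J_{K^+}$. So its rank is $1+[K:F]-[K^+:F]$.

We have $\varphi_{\xi,\xi_0}(g)=\varphi_{\xi,g^{-1}\xi_0}(1)$, and $\mathcal G$ acts transitively on $J_K$. Hence the types $\varphi_{\xi,\xi_0}$ span a space of this dimension. The space contains the type of $\tilde\pi$, since $\sum_\xi\varphi_{\xi,\xi_0}=1$.

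In the remaining proofs we use a consequence of the functional equation of $\exp$. If $y$ lies in the $k$-span of $\tilde\pi,y_1,\dots,y_j$, then $\exp y$ is algebraic over $k(\exp y_1,\dots,\exp y_j)$.

**Proof of Corollary 1.** Let $\rho$ be the right side of (1). Any finite subset of $\mathcal E$ is algebraic over a field
$$T=k(y_1,\dots,y_n,\exp y_1,\dots,\exp y_n)$$
in which each $y_j$ is algebraic over $k(\exp y_1,\dots,\exp y_{j-1})$. By the preceding remark, we may discard every $y_j$ that lies in the span of $\tilde\pi$ and its predecessors. Theorem A then applies. Since $\operatorname{trdeg}_kT\le n$, the symbols have transcendence degree at least $\rho$ over $T$. The same bound therefore holds over $\mathcal E$, and (1) gives the upper bound.

For $\mathcal L$, argue in the same way with $T=k(\tilde\pi,y,\exp y)$. Here, for each $j$, one of $y_j$ and $\exp y_j$ is algebraic over the field generated by $\tilde\pi$ and the earlier pairs. Now $\operatorname{trdeg}_kT\le n+1$, which gives the lower bound $\rho-1$. The upper bound holds because $\tilde\pi\in\mathcal L$ is transcendental over $k$ and algebraic over the field of the symbols. ∎

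**Proof of Corollary 2.** Suppose there is a nontrivial relation. Choose finitely many symbols such that its coefficients, and the given $n$ elements of $\mathcal P$, are algebraic over the field they generate. By part 1 of Theorem A, the field in part 2 then has transcendence degree less than $\rho+n$. This is a contradiction. ∎

**Proof of Corollary 3.** If $\tilde\pi$ is not in the $k$-span of the $y_j$, apply Theorem A with no symbols. Otherwise, note that the transcendence degree depends only on this span. Choose a basis $\tilde\pi,y'_1,\dots,y'_{n-1}$ of it, and apply Theorem A to $y'_1,\dots,y'_{n-1}$ with the single symbol $\tilde\pi$. ∎

## References

[ABP] G. W. Anderson, W. D. Brownawell, M. A. Papanikolas, *Determination of the algebraic relations among special Γ-values in positive characteristic*, Ann. of Math. 160 (2004).

[Am] M. Amou, *Algebraic independence of the values of certain functions at a transcendental number*, Acta Arith. 59 (1991).

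[An] Y. André, *Une introduction aux motifs*, Panoramas et Synthèses 17, SMF, 2004.

[AT] G. W. Anderson, D. S. Thakur, *Tensor powers of the Carlitz module and zeta values*, Ann. of Math. 132 (1990).

[BCPW] W. D. Brownawell, C.-Y. Chang, M. A. Papanikolas, F.-T. Wei, *Function field analogue of Shimura's conjecture on period symbols*, arXiv:2203.09131.

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

[CG] Y.-T. Chen, O. Gezmiş, *On special values of meromorphic Drinfeld modular forms of arbitrary rank at CM points*, arXiv:2512.04490.

[De1] L. Denis, *Indépendance algébrique et exponentielle de Carlitz*, Acta Arith. 69 (1995).

[De2] L. Denis, *Indépendance algébrique de logarithmes en caractéristique p*, Bull. Austral. Math. Soc. 74 (2006).

[MN] A. Maurischat, C. Namoijam, *Algebraic independence of periods of Anderson modules and their hyperderivatives*, arXiv:2609.24699.

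[Ne] Yu. V. Nesterenko, *Modular functions and transcendence questions*, Sb. Math. 187 (1996).

[Pa] M. A. Papanikolas, *Tannakian duality for Anderson–Drinfeld motives and algebraic independence of Carlitz logarithms*, Invent. Math. 171 (2008).

[Pe] F. Pellarin, *On a variant of Schanuel conjecture for the Carlitz exponential*, J. Théor. Nombres Bordeaux 29 (2017).

[Th] A. Thiery, *Théorème de Lindemann–Weierstrass pour les modules de Drinfeld*, Compositio Math. 95 (1995).

[We] F.-T. Wei, *Algebraic relations among special gamma values and the Chowla–Selberg phenomenon over function fields*, arXiv:2207.01165.
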